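\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newenvironment{pf}{{\noindent \bf Proof. }}{\hfill $\Box$\medskip}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\cM}{\mathcal M}
\newcommand{\cH}{\mathcal H}
\newcommand{\dd}{\,{\rm d}}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\mo}{mo}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator*{\osc}{osc}

\begin{document}

\begin{center}
\textbf{\Large H\"older Continuity for Parabolic Systems with an Antisymmetric
Potential and Uniqueness for the $H$-Surface Flow}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\vskip5mm

\begin{center}
\begin{minipage}{120mm}
\small \textbf{Abstract.}
We consider the system
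$\partial_t u-\Div(a\nabla u)=\Omega\cdot\nabla u$ in any space dimension,
where $a(x,t)$ is bounded, measurable and uniformly elliptic, and $\Omega$ is
antisymmetric. We prove that every solution in $L^2_tH^1_x$ is locally H\"older
continuous if $\Omega$ is small in the scale invariant Morrey space.
No further condition is imposed on $\nabla u$ or $\partial_t u$.
This is a common extension of the De Giorgi--Nash theorem and the elliptic
theorems of Rivi\`ere and Rivi\`ere--Struwe. The proof rotates a test function
scale by scale, so that the critical term becomes a space-time divergence.
As an application, the heat flow of surfaces with bounded Lipschitz prescribed
mean curvature has at most one solution in $C([0,T];H^1)$.
\end{minipage}
\end{center}

\section{Introduction}

We are concerned with cancellations in the product
$\Omega\cdot\nabla u=\Omega_j\partial_j u$, where $u$ takes values in $\R^m$ and
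$\Omega_1,\dots,\Omega_n$ take values in the space $so(m)$ of real antisymmetric
matrices. Repeated indices are summed. An elementary instance is the
ordinary differential equation
\[
-u''=\Omega u',
\]
for which $|u'|$ is constant, however large $\Omega$ may be.

A second instance is the elliptic system
\begin{equation}\label{eq:ell}
-\Delta u=\Omega\cdot\nabla u,\qquad \Omega,\nabla u\in L^2 .
\end{equation}
The right-hand side is only integrable, but it equals $\Div(\Omega u)$ if
$\Div\Omega=0$. Rivi\`ere \cite{Ri} discovered that antisymmetry is a substitute
for the latter condition, since a small antisymmetric potential can be made
divergence free by a rotation, the Coulomb gauge. He deduced that
solutions of \eqref{eq:ell} are continuous in two dimensions.

For the heat operator, a rotation also acts on $\partial_t u$, and
the Coulomb gauge has no regularity in time. There is a different identity,
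however. If a matrix valued function $w$ solves the backward equation
$\partial_t w+\Div(\nabla w-\Omega)=0$, then
\begin{equation}\label{eq:model}
w(\partial_t u-\Delta u)-\Omega\cdot\nabla u
=\partial_t(wu)+\Div\big((\nabla w-\Omega)u-w\nabla u\big).
\end{equation}
This cannot be applied directly to a weak solution, because $w$ is unbounded in
general. We will apply it to one scale of $w$ at a time. Antisymmetry
allows us to compose the infinitely many resulting corrections without any growth.

The method does not use the Fourier transform, and we can treat the system
\begin{equation}\label{eq:main}
\partial_t u-\partial_i(a_{ij}\partial_j u)=\Omega_j\partial_j u ,
\end{equation}
where $a=(a_{ij}(x,t))$ is a real measurable $n\times n$ matrix, not necessarily
symmetric, such that for some $0<\lambda\le1$
\begin{equation}\label{eq:a}
\lambda|e|^2\le ae\cdot e,\qquad |ae|\le\lambda^{-1}|e|,\qquad e\in\R^n .
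\end{equation}
For $z=(x,t)$ and $z'=(x',t')$ in $\R^{n+1}$ we put
\[
d(z,z'):=\max\{|x-x'|,|t-t'|^{\frac12}\},\qquad
Q_r(z):=B_r(x)\times(t-r^2,t+r^2).
\]
Thus $Q_r(z)$ is an open ball of the metric $d$. We write $Q_r=Q_r(0)$.
The symbol $\nabla$ always denotes the gradient in $x$. The Morrey norm which is invariant
under the scaling of \eqref{eq:main} is
\[
\|\Omega\|_{\cM}:=\sup_{z\in\R^{n+1},\,r>0}
\Big(r^{-n}\int_{Q_r(z)}|\Omega|^2\Big)^{\frac12},
\]
where $\Omega$ is extended by zero outside its domain.

\vskip3mm

The plan of the paper is the following. Subsection~\ref{subsec:1.1} contains the
regularity theorem for \eqref{eq:main}, and subsection~\ref{subsec:1.2} contains the
uniqueness theorem for two-dimensional flows. Section~\ref{sec:2} collects
estimates for scalar equations and for maximal functions. The two theorems are
proved in sections~\ref{sec:3} and~\ref{sec:4}.

\subsection{H\"older Estimate}\label{subsec:1.1}

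By a weak solution of \eqref{eq:main} in an open set $U\subset\R^{n+1}$ we mean a
function $u:U\to\R^m$ with $u,\nabla u\in L^2(U)$ which satisfies \eqref{eq:main}
in the sense of distributions. Let $\gamma=\gamma(n,\lambda)\in(0,1]$ be the
De Giorgi--Nash exponent for the scalar equation, recalled in
Lemma~\ref{lem:nash}. If $a$ is the identity matrix, we take $\gamma=1$.

\begin{thm}\label{Thm:1}
Let $n,m\ge1$ and $0<\alpha<\gamma$. There exist $\varepsilon_0>0$ and $C>0$,
depending only on $n,m,\lambda,\alpha$, with the following property. Suppose that
$a$ satisfies \eqref{eq:a} and that $\Omega_1,\dots,\Omega_n\in L^2(Q_1;so(m))$ satisfy
\[
\|\Omega\|_{\cM}\le\varepsilon_0 .
\]
Then every weak solution $u$ of \eqref{eq:main} in $Q_1$ has a continuous
representative, and for all $z,z'\in Q_{1/2}$ and $0<r\le1/2$,
\begin{gather}
|u(z)-u(z')|\le C\,d(z,z')^\alpha\|\nabla u\|_{L^2(Q_1)},\label{eq:holder}\\
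\int_{Q_r(z)}|\nabla u|^2\le C r^{n+2\alpha}\|\nabla u\|^2_{L^2(Q_1)}.\label{eq:morrey}
\end{gather}
\end{thm}

\noindent
{\bf Remark. }
(1) For $n\ge2$ we have $\|\Omega\|_{\cM}\le C\|\Omega\|_{L^\infty_tL^n_x}$.
By rescaling, weak solutions are locally H\"older continuous whenever
$\Omega\in C_tL^n_x$, without smallness. For $n=2$ this is the natural parabolic
counterpart of Rivi\`ere's theorem. Since $a$ is only measurable, it may
depend on $u$ and $\nabla u$.

\vskip2mm

\noindent
(2) Neither hypothesis on $\Omega$ can be removed. The function
$u=\log\log(1/|x|)$ solves $-\Delta u=|\nabla u|^2$ near $0\in\R^2$, and
$\Omega=\nabla u$ is small in $L^2$ on small discs (compare \cite{Freh}).
Hence antisymmetry is needed. The harmonic map $x/|x|$ on $\R^3$ solves \eqref{eq:ell}
with an antisymmetric potential of finite Morrey norm (see \cite{RS}).
Hence smallness is needed.

\vskip3mm

We now compare the theorem with earlier work. The case $\Omega=0$ is the theorem of
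De Giorgi and Nash (see \cite{Na,Mo}), which we use in the proof. For \eqref{eq:ell} with
$n\ge3$, Rivi\`ere and Struwe \cite{RS} proved H\"older continuity when both
$\Omega$ and $\nabla u$ are small in the Morrey norm; see Bayer \cite{Ba} for a
recent result in Lorentz spaces. The effect of antisymmetry depends on the principal
part: for the $n$-Laplacian with $n\ge3$, discontinuous solutions have been found by Martino and
Schikorra \cite{MS} and by Schlagenhauf \cite{Sc}.
The parabolic results known to us concern particular geometric flows and
require $\partial_tu\in L^2$. Feldman \cite{Fe} and Chen, Li and Lin \cite{CLL} treated
harmonic map flows into spheres under stationarity or local energy and monotonicity
inequalities. Huang and Wang \cite{HW} treated homogeneous targets, assuming that
$\nabla u$ and $\partial_tu$ are both small in Morrey norms. To our knowledge, the regularity
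problem for \eqref{eq:main} with a general antisymmetric potential was open even for the
heat operator with $n=2$.

Because the coefficients are only measurable, the theorem also gives information on
time independent problems. Ishizuka and Wang \cite{IW} obtained the following
conclusion for general $C^5$ targets under the additional assumption that the metric
belongs to $VMO$.

\begin{cor}\label{cor:1}
Let $n\ge3$, let $g$ be a bounded, measurable and uniformly positive metric on an open set
$D\subset\R^n$, and let $\mathcal N\subset\R^m$ be a closed $C^2$ submanifold. Suppose that
$u\in H^1(D;\mathcal N)$ is weakly harmonic with respect to $g$ and that, for some $C_0$,
\begin{equation}\label{eq:quasi}
r^{2-n}\int_{B_r(x)}|\nabla u|^2\le C_0R^{2-n}\int_{B_R(x)}|\nabla u|^2
\quad\text{if } r\le R,\ B_R(x)\subset D .
\end{equation}
Then $u$ is locally H\"older continuous outside a relatively closed set whose
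$(n-2)$-dimensional Hausdorff measure is zero.
\end{cor}

Let us describe the proof of Theorem~\ref{Thm:1}. We solve the adjoint scalar
equation for $w$ as in \eqref{eq:model}, and denote by $w^s$ its mollification at
scale $s$. Given a row vector valued test function $\varphi$, we solve
\[
\partial_s\Phi^s=\Phi^s\,\partial_sw^s+\partial_s\varphi^s
\]
at each point of space-time. The function $\Phi^s$ is bounded uniformly in $s$, since
$\partial_sw^s$ is antisymmetric. When the system is tested with $\Phi^s$ and the result
is differentiated in $s$, the leading term is a div-curl product in space-time, in the
sense of \cite{CLMS}. One integration by parts leaves only terms which can be estimated by
maximal functions. The construction of a gauge one frequency at a time is due to
Tao \cite{Ta} for wave maps, and its exactly orthogonal version, by an ordinary
differential equation in the frequency, is due to Sterbenz and Tataru \cite{ST}.

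There is a second difficulty. Since $\nabla u$ is only in $L^2$, the supremum of the scale
invariant norms of $u$ is not known to be finite, and it cannot be absorbed in the usual
way. We absorb instead a weak $L^2$ norm with respect to the Hausdorff content
of codimension two, which is finite for every weak solution.

\subsection{Uniqueness for the $H$-Surface Flow}\label{subsec:1.2}

Let $D\subset\R^2$ be a bounded Lipschitz domain. We consider
\begin{equation}\label{eq:flow}
\left\{
\begin{aligned}
&\partial_tu-\Delta u=\big(A_j(u)[\nabla u]\big)\partial_ju, &&\text{in } D\times(0,T),\\
&u=u_0, &&\text{on } \partial D\times(0,T),\\
&u(\cdot,0)=u_0, &&\text{in } D,
\end{aligned}
\right.
\end{equation}
where $A_1(y)$ and $A_2(y)$ are linear maps from $\R^{m\times2}$ to $so(m)$ for each
$y\in\R^m$. The main example is the heat flow of surfaces in $\R^3$ with prescribed mean
curvature $H:\R^3\to\R$,
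\begin{equation}\label{eq:H}
\partial_tu-\Delta u=-2H(u)\,\partial_1u\times\partial_2u .
\end{equation}
It has the form \eqref{eq:flow} because the vector product with $\partial_1u$ is an
antisymmetric map. By \cite{Ri}, the Euler--Lagrange operators of the conformally invariant
quadratic Lagrangians in two dimensions, including that of harmonic maps, have the same structure.

\vskip3mm

\noindent{\bf Definition. }
Let $u_0\in H^1(D;\R^m)$. A function
\[
u\in L^\infty(0,T;H^1(D))\cap C([0,T];L^2(D))
\]
is a finite energy solution of \eqref{eq:flow} if it satisfies the equation in the sense
of distributions, $u(0)=u_0$, and $u(t)-u_0\in H^1_0(D)$ for all $t$.

\vskip3mm

Such a function is weakly continuous from $[0,T]$ to $H^1(D)$.

\begin{thm}\label{Thm:2}
Let $A_1,A_2$ be bounded Borel functions.
\begin{enumerate}
\item If a finite energy solution $u$ of \eqref{eq:flow} belongs to $C([0,T];H^1)$, then
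$u$ is locally H\"older continuous and $\nabla u$ is locally bounded in $D\times(0,T)$.
\item If $A_1,A_2$ are also Lipschitz continuous, then there exists
$\varepsilon_1=\varepsilon_1(D,A_1,A_2)>0$ such that, for every $u_0\in H^1$,
there is at most one finite energy solution satisfying
\begin{equation}\label{eq:jump}
\limsup_{t\downarrow t_0}\|\nabla u(t)\|_{L^2}^2\le\|\nabla u(t_0)\|_{L^2}^2+\varepsilon_1^2
\quad\text{for all } t_0\in[0,T).
\end{equation}
In particular, there is at most one solution in $C([0,T];H^1)$.
\end{enumerate}
\end{thm}

For the existence of solutions of \eqref{eq:H}, see Rey \cite{Re} and B\"ogelein, Duzaar and
Scheven \cite{BDS}. C.~Wang \cite{Wa} proved partial regularity for bounded Lipschitz $H$, and
Cheng, Lin and Zhou \cite{CLZ} recently studied weak solutions with small energy on the disc.
For the harmonic map flow, Freire \cite{Frei} proved uniqueness when the energy is
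non-increasing, and Rupflin \cite{Ru} allowed small upward jumps. In
\cite{Wa,CLZ,Frei,Ru} the condition $\partial_tu\in L^2$ is part of the definition
of a solution, so that elliptic theory is available at almost every time. In
Theorem~\ref{Thm:2} we only know that $\partial_tu\in L^\infty(0,T;H^{-1}+L^1)$.

Theorem~\ref{Thm:1} supplies the missing gradient bound. Once it is available, we conclude by the
Hardy inequality and a singular Gronwall inequality, as in Huang and Wang \cite{HW}
(see also L.~Wang \cite{LW}).

\section{Preliminaries}\label{sec:2}

We extend $a$ to $\R^{n+1}$ by the identity matrix. H\"older norms $\|\cdot\|_{C^\beta}$,
which include the supremum norm, and Lipschitz constants $\Lip(\cdot)$ are taken with
respect to $d$. We write $(h)_{z,r}$ for the mean of $h$ over $Q_r(z)$, and
\[
\mo(h;z,r):=\big(|h-(h)_{z,r}|\big)_{z,r}.
\]
For $b\in C_0^\infty(\R^{n+1})$ and any $s>0$ we have
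\begin{equation}\label{eq:lip}
\Lip(b)\le C\big(s^{-1}\|b\|_{L^\infty}+\|\nabla b\|_{L^\infty}+s\|\partial_tb\|_{L^\infty}\big).
\end{equation}
The Vitali lemma is used in the following form. A family of balls with bounded radii has a
countable disjoint subfamily such that each ball of the family meets a selected ball of at
least half its radius.

\subsection{Scalar Equations with Measurable Coefficients}

\begin{lem}\label{lem:poincare}
If $h,\nabla h,J\in L^1(Q_r(z))$ and $\partial_th+\Div J=0$ there, then
\[
\mo(h;z,r)\le Cr\,\big(|\nabla h|+|J|\big)_{z,r}.
\]
\end{lem}

\begin{pf}
By scaling, let $Q_r(z)=Q_1$. Fix $\psi\in C_0^\infty(B_1)$ with $\int\psi=1$ and put
$\bar h(t)=\int\psi\,h(\cdot,t)\dd x$. The Poincar\'e inequality in $x$ gives
$\|h-\bar h\|_{L^1(Q_1)}\le C\|\nabla h\|_{L^1(Q_1)}$. Since
$\bar h'=\int\nabla\psi\cdot J\dd x$, the oscillation of $\bar h$ is at most $C\|J\|_{L^1(Q_1)}$.
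\end{pf}

\begin{lem}{\rm(}\cite{Na,Mo}, \cite[Chapter VI]{Li}{\rm)}\label{lem:nash}
There exist $\gamma\in(0,1]$ and $C$, depending only on $n,\lambda$, with the following property.
If $h,\nabla h\in L^2(Q_R(z))$ and $\partial_th=\partial_i(a_{ij}\partial_jh)$ in $Q_R(z)$, then
\[
\osc_{Q_r(z)}h\le C\Big(\frac rR\Big)^\gamma\mo(h;z,R),\qquad 0<r\le R/2 .
\]
For the heat equation one can take $\gamma=1$.
\end{lem}

Together with the Caccioppoli inequality and Lemma~\ref{lem:poincare}, this gives
\begin{equation}\label{eq:decay0}
\big(|\nabla h|^2\big)_{z,r}^{\frac12}\le C\Big(\frac rR\Big)^{\gamma-1}\big(|\nabla h|\big)_{z,R},
\qquad 0<r\le R/4 .
\end{equation}
By time reversal, \eqref{eq:decay0} also holds for the adjoint equation
$\partial_th+\partial_j(a_{ij}\partial_ih)=0$. Below, an energy solution means the unique solution
of a linear initial value problem which belongs to $C_tL^2_x\cap L^2_tH^1_x$ on bounded time intervals.

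\begin{lem}\label{lem:adjoint}
Let $0\le\beta<\gamma$. Suppose that $g=(g_1,\dots,g_n)$ vanishes outside $Q_{12}$ and that
$\int_{Q_r(z)}|g|^2\le K^2r^{n+2\beta}$ for all $z$ and $r$. Let $w$ be the energy solution of
\begin{equation}\label{eq:adjoint}
\partial_tw+\partial_j(a_{ij}\partial_iw-g_j)=0\quad\text{in }\R^{n+1}
\end{equation}
which vanishes for large $t$. Then
\[
\int_{Q_r(z)}|\nabla w|^2\le CK^2r^{n+2\beta}\quad\text{for all } z,r .
\]
If $\beta>0$, we also have $\|w\|_{C^\beta}\le CK$.
\end{lem}

\begin{pf}
The energy inequality gives $\sup_t\|w(t)\|_{L^2}+\|\nabla w\|_{L^2}\le CK$, which covers the case
$r\ge1$. For $R\le1$, let $\widetilde w$ solve \eqref{eq:adjoint} in $Q_R(z)$ with zero values on the top
and on the lateral boundary. Then $\int_{Q_R(z)}|\nabla\widetilde w|^2\le CK^2R^{n+2\beta}$. Applying
\eqref{eq:decay0} to $w-\widetilde w$, we obtain for $r\le R$
\[
\int_{Q_r(z)}|\nabla w|^2\le C\Big(\frac rR\Big)^{n+2\gamma}\int_{Q_R(z)}|\nabla w|^2+CK^2R^{n+2\beta}.
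\]
As $\beta<\gamma$, the standard iteration \cite[Chapter III, Lemma 2.1]{Gi} proves the first assertion.
Lemma~\ref{lem:poincare} then gives $\mo(w;z,r)\le CKr^\beta$. For $\beta>0$ this bounds the H\"older
seminorm by Campanato's criterion, and the bound for $\sup_t\|w(t)\|_{L^2}$ then controls $\|w\|_{L^\infty}$.
\end{pf}

\subsection{Maximal Functions and Hausdorff Content}

Let $Mh(z)=\sup_{r>0}(|h|)_{z,r}$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:mean}
(|h|)_{z,r}\le Cr^{-1}\|h\|_{\cM}.
\end{equation}

\begin{lem}{\rm(}\cite{CF}{\rm)}\label{lem:HL}
We have $\|Mh\|_{\cM}\le C\|h\|_{\cM}$.
\end{lem}

\begin{pf}
To estimate $Mh$ on $Q_r(z)$, apply the $L^2$ maximal theorem to $h1_{Q_{2r}(z)}$.
The maximal function of the remaining part is at most $Cr^{-1}\|h\|_{\cM}$ on $Q_r(z)$ by \eqref{eq:mean}.
\end{pf}

\noindent{\bf Definition. }
For $S\subset\R^{n+1}$ and $h:\R^{n+1}\to[0,\infty]$, we define
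\begin{gather*}
\cH(S):=\inf\Big\{\sum_ir_i^n\ \Big|\ S\subset\bigcup_iQ_{r_i}(z_i)\Big\},\qquad
\int_Sh\dd\cH:=\int_0^\infty\cH\big(S\cap\{h>\tau\}\big)\dd\tau,\\
M_{\cH}h(z):=\sup_{r>0}r^{-n}\int_{Q_r(z)}h\dd\cH,\qquad
[h]:=\sup_{\tau>0}\tau\,\cH\big(\{h>\tau\}\big)^{\frac12}.
\end{gather*}

\vskip2mm

The content $\cH$ is monotone and countably subadditive. We have $\cH(Q_r(z))=r^n$. Indeed, if $Q_r(z)$ is
covered by balls of radii $r_i\le r$, then $\sum r_i^n\ge r^{-2}\sum r_i^{n+2}\ge r^n$ by comparison of volumes.
If $W\ge0$ satisfies $\int_{Q_r(z)}W\le Kr^n$ for all $z,r$, then $\int_SW\le K\cH(S)$ for measurable $S$.
Hence, for measurable $h\ge0$,
\begin{equation}\label{eq:frostman}
\int_SWh\dd z\le K\int_Sh\dd\cH .
\end{equation}

The next lemma is a parabolic variant of the capacitary maximal inequality of Chen, Ooi and
Spector \cite{COS}. We include the proof.

\begin{lem}\label{lem:cap}
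There exists $C_*=C_*(n)\ge1$ such that $[M_{\cH}h]\le C_*[h]$.
\end{lem}

\begin{pf}
For a set $S$ and $0<\vartheta\le1$, let $S^\vartheta$ be the set of $z$ such that
$\cH(S\cap Q_r(z))>\vartheta r^n$ for some $r=r(z)$. We first show that
\begin{equation}\label{eq:density}
\cH(S^\vartheta)\le C\vartheta^{-1}\cH(S).
\end{equation}
Let $\{Q_{r_i}(z_i)\}$ cover $S$, with $\sum r_i^n<\infty$, and let
$z\in S':=S^\vartheta\setminus\bigcup_iQ_{2r_i}(z_i)$ and $r=r(z)$. If $Q_{r_i}(z_i)$ meets $Q_r(z)$, then
$2r_i\le d(z,z_i)<r+r_i$, so that $z_i\in Q_{2r}(z)$. Therefore
\[
\vartheta r^n<\sum_{i:\,z_i\in Q_{2r}(z)}r_i^n .
\]
The Vitali lemma for the balls $Q_{2r(z)}(z)$ gives $\cH(S')\le10^n\vartheta^{-1}\sum r_i^n$,
and \eqref{eq:density} follows.

Now let $S_k=\{h>2^k\tau\}$ and $\vartheta_k=2^{-3k/2}$ for $k\ge0$. If $z$ belongs to none of the sets
$S_k^{\vartheta_k}$, then $M_{\cH}h(z)\le\tau+\sum_k2^k\tau\vartheta_k\le5\tau$. Hence
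\[
\cH\big(\{M_{\cH}h>5\tau\}\big)\le C\sum_{k\ge0}2^{\frac32k}(2^k\tau)^{-2}[h]^2\le C\tau^{-2}[h]^2 ,
\]
which is the assertion.
\end{pf}

\section{Proof of Theorem~\ref{Thm:1}}\label{sec:3}

Let $u$ be a weak solution of \eqref{eq:main}, and put
\[
F:=\Omega_j\partial_ju\in L^1,\qquad \varepsilon:=\|\Omega\|_{\cM}.
\]
We assume $\varepsilon\le1$. We regard $u$ as a column vector and test functions as row vectors.
The equation reads
\begin{equation}\label{eq:weak}
\langle\partial_tu,\psi\rangle+\int a_{ij}\,\partial_i\psi\,\partial_ju=\int\psi F,
\qquad\psi\in C_0^\infty .
\end{equation}
For a ball $Q=Q_r(z)$ contained in the domain of $u$, we define
\begin{gather*}
\mu(Q):=\int_Q|\nabla u|+\sup\Big\{\int bF\ \Big|\ b\in C_0^\infty(Q),\ \Lip(b)\le1\Big\},\\
f(z,r):=r^{-n-1}\mu(Q_r(z)).
\end{gather*}
The set function $\mu$ is monotone. The function $f$ is lower semicontinuous, and it is invariant under the
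parabolic scaling of \eqref{eq:main}. Since the admissible functions $b$ satisfy $|b|\le r$, we have
\begin{equation}\label{eq:fL2}
f(z,r)^2\le Cr^{-n}\int_{Q_r(z)}|\nabla u|^2 .
\end{equation}
We also have, whenever $Q_{R+2s}(z_0)$ lies in the domain,
\begin{equation}\label{eq:super}
\int_{Q_R(z_0)}\mu(Q_s(z))\dd z\le Cs^{n+2}\mu(Q_{R+2s}(z_0)).
\end{equation}
To see this, take a maximal $s$-separated subset $\{y_k\}$ of $Q_R(z_0)$. The left-hand side is at most
$Cs^{n+2}\sum_k\mu(Q_{2s}(y_k))$. No point lies in more than $L=L(n)$ of the balls $Q_{2s}(y_k)$. Thus, if
$b_k\in C_0^\infty(Q_{2s}(y_k))$ and $\Lip(b_k)\le1$, then $\Lip(\sum b_k)\le2L$. It follows that
$\sum_k\mu(Q_{2s}(y_k))\le2L\mu(Q_{R+2s}(z_0))$, which proves \eqref{eq:super}.

In the next two propositions $u$ is a weak solution in $Q_{12}$, and we write
\[
u^*(z):=\sup_{0<r\le8}f(z,r)\quad(z\in Q_4),\qquad I:=\int_{Q_4}u^*\dd\cH .
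\]
Since $Q_2\subset Q_3(z)$ for $z\in Q_1$ and $\cH(Q_1)=1$, we have
\begin{equation}\label{eq:top}
\mu(Q_2)\le CI .
\end{equation}

\begin{prop}\label{prop:key}
Let $\beta=\gamma/2$. Let $\varphi$ be a row vector valued function with compact support in $Q_1$ and
$\|\varphi\|_{C^\beta}\le1$. Suppose that there exists $\Gamma\ge0$ with $\|\Gamma\|_{\cM}\le1$ such that
\begin{equation}\label{eq:Gamma}
\mo(\varphi;z,s)\le s\,(\Gamma)_{z,s}\quad\text{for all } z\in\R^{n+1},\ 0<s\le1 .
\end{equation}
Then
\[
\Big|\int\varphi F\Big|\le C\varepsilon I,\qquad C=C(n,m,\lambda).
\]
\end{prop}

\begin{pf}
We divide the argument into five steps.

\vskip2mm

\noindent{\bf Step 1. }(A divergence free field in space-time.)
We solve \eqref{eq:adjoint} for each matrix entry with $g_j=\Omega_j$. By linearity the solution $w$ takes
values in $so(m)$. We write $\partial_0=\partial_t$, let the indices $p,q$ run over $0,\dots,n$ and the indices $i,j$
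over $1,\dots,n$, and put
\[
X_0:=w,\qquad X_j:=a_{ij}\partial_iw-\Omega_j,\qquad G:=|\nabla w|+|\Omega| .
\]
Then $\partial_pX_p=0$, and Lemma~\ref{lem:adjoint}, used with exponent $0$, gives $\|G\|_{\cM}\le C\varepsilon$.

Fix a nonnegative $\eta\in C_0^\infty(Q_1)$ which is even in each variable and has integral one. For $0<s\le1$, let
$\eta_s(x,t)=s^{-n-2}\eta(x/s,t/s^2)$ and $h^s=\eta_s*h$. A dot denotes the operator $s\partial_s$. We have
\begin{equation}\label{eq:chi}
\dot\eta_s=-\partial_q\chi_q,\qquad\text{where }\chi_0:=2t\,\eta_s,\quad\chi_j:=x_j\eta_s .
\end{equation}
Since $\partial_q(\chi_p*X_q)=0$, it follows that
\begin{equation}\label{eq:xi}
\dot X_p^s=\partial_q\xi_{pq},\qquad \xi_{pq}:=\chi_p*X_q-\chi_q*X_p=-\xi_{qp}.
\end{equation}
We approximate the potential by
\[
\widetilde\Omega^s_j:=a_{ij}\partial_iw^s-X_j^s ,
\]
which converges to $\Omega_j$ in $L^2$ as $s\to0$.

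Put $G_s(z)=(G)_{z,s}$, $\Gamma_s(z)=(\Gamma)_{z,s}$ and
\[
N_s(z):=\sup_{s\le\sigma\le1}\big(G_\sigma(z)+\Gamma_\sigma(z)\big).
\]
By \eqref{eq:mean}, $G_s\le C\varepsilon/s$ and $\Gamma_s\le C/s$. Let $\partial^k$ denote any derivative of parabolic
order $k\le3$, where $\partial_t$ has order two. Lemma~\ref{lem:poincare} gives $\mo(w;z,s)\le CsG_s(z)$. The kernels
$\dot\eta_s$, $\chi_j$ and all derivatives of $\eta_s$ have integral zero. Using also \eqref{eq:Gamma}, we obtain the pointwise bounds
\begin{equation}\label{eq:moll}
\begin{aligned}
&|\partial^kw^s|\le Cs^{1-k}G_s, &&|\partial^k\varphi^s|\le Cs^{1-k}\Gamma_s &&(k\ge1),\\
&|\partial^k\dot w^s|\le Cs^{1-k}G_s, &&|\partial^k\dot\varphi^s|\le Cs^{1-k}\Gamma_s &&(k\ge0),\\
&|\partial^k\xi_{0j}|\le Cs^{2-k}G_s, &&|\xi_{ij}|+s|\widetilde\Omega^s|\le CsG_s &&(k\ge0).
\end{aligned}
\end{equation}
The H\"older continuity of $\varphi$ gives in addition $|\dot\varphi^s|\le Cs^\beta$.

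\vskip2mm

\noindent{\bf Step 2. }(The rotated test function.)
For each $z$ we define the row vector $\Phi^s(z)$, $0<s\le1$, by the linear equation
\begin{equation}\label{eq:ode}
\dot\Phi^s=\Phi^s\dot w^s+\dot\varphi^s,\qquad\Phi^1=\varphi^1 .
\end{equation}
It is smooth in $(s,z)$, and its support lies in a fixed compact subset of $Q_2$. We claim that
\begin{equation}\label{eq:Phi}
|\Phi^s|\le C,\qquad|\dot\Phi^s|\le Cs(G_s+\Gamma_s),\qquad
|\partial^k\Phi^s|\le Cs^{1-k}N_s\quad(k=1,2,3).
\end{equation}
Since $\dot w^s$ is antisymmetric, $Y\dot w^s$ is orthogonal to $Y$ for each row vector $Y$. Hence every solution of
$\dot Y^s=Y^s\dot w^s+Z^s$ satisfies
\begin{equation}\label{eq:orth}
|Y^s|\le|Y^1|+\int_s^1|Z^\sigma|\,\frac{{\rm d}\sigma}{\sigma}.
\end{equation}
This is the only place where antisymmetry is used. The first bound in \eqref{eq:Phi} follows from \eqref{eq:orth} and
$|\dot\varphi^\sigma|\le C\sigma^\beta$. The second then follows from \eqref{eq:ode} and \eqref{eq:moll}.

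For $k=1$ a direct use of \eqref{eq:orth} would lose a logarithm. We therefore consider
\[
Y_i^s:=\partial_i\Phi^s-\Phi^s\partial_iw^s-\partial_i\varphi^s .
\]
By \eqref{eq:ode},
\[
\dot Y_i^s=\partial_i\Phi^s\,\dot w^s-\dot\Phi^s\partial_iw^s
=Y_i^s\dot w^s+\big(\Phi^s\partial_iw^s+\partial_i\varphi^s\big)\dot w^s-\dot\Phi^s\partial_iw^s .
\]
The last two terms are bounded by $Cs(G_s+\Gamma_s)^2$, and $|Y_i^1|\le CG_1$. Thus
\[
|Y_i^s|\le CG_1+C\int_s^1\min\{N_s,\sigma^{-1}\}^2\dd\sigma\le CN_s ,
\]
which proves the case $k=1$. For $k=2$, and then $k=3$, we apply $\partial^k$ to \eqref{eq:ode}. The function
$Y=\partial^k\Phi$ solves an equation of the above form, in which $Z^\sigma$ is a sum of $\partial^k\dot\varphi^\sigma$ and of
products $\partial^l\Phi^\sigma\,\partial^{k-l}\dot w^\sigma$ with $0\le l<k$. By the cases already proved and by
$\sigma G_\sigma\le C$, we have $|Z^\sigma|\le C\sigma^{1-k}N_s$ for $s\le\sigma\le1$. Also $|Y^1|\le C\Gamma_1$.
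Since $k\ge2$, \eqref{eq:orth} completes the proof of \eqref{eq:Phi}.

\vskip2mm

\noindent{\bf Step 3. }(The cancellation.)
We define
\[
E(s):=\int\Phi^s\big(\Omega_j-\widetilde\Omega_j^s\big)\partial_ju-\int\varphi^sF .
\]
This is a smooth function on $(0,1]$. Since $\Phi^s$ is uniformly bounded, $\widetilde\Omega^s\to\Omega$ in $L^2$ and
$\varphi^s\to\varphi$ uniformly, we have $E(s)\to-\int\varphi F$ as $s\to0$. Moreover
$E(1)=-\int\varphi^1\widetilde\Omega^1_j\partial_ju$, so that $|E(1)|\le C\varepsilon I$ by \eqref{eq:moll} and
\eqref{eq:top}. It remains to prove that
\begin{equation}\label{eq:goal}
\int_0^1|\dot E(s)|\,\frac{{\rm d}s}{s}\le C\varepsilon I .
\end{equation}

We omit the superscript $s$ from $\Phi^s,\dot w^s,\dot X^s$ and $\widetilde\Omega^s$. By \eqref{eq:ode},
\[
\dot E=\int\Phi\dot wF-\int\Phi\big(a_{ij}\partial_i\dot w-\dot X_j\big)\partial_ju
-\int\dot\Phi\,\widetilde\Omega_j\partial_ju .
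\]
We rewrite the first integral by \eqref{eq:weak} with $\psi=\Phi\dot w$. The terms containing $a_{ij}\partial_i\dot w$
cancel, and we are left with
\[
\dot E=\big\langle\partial_pu,\Phi\dot X_p\big\rangle
+\int\big(a_{ij}\,\partial_i\Phi\,\dot w-\dot\Phi\,\widetilde\Omega_j\big)\partial_ju .
\]
By \eqref{eq:xi}, $\Phi\dot X_p=\partial_q(\Phi\xi_{pq})-\partial_q\Phi\,\xi_{pq}$. The first part does not contribute,
because $\partial_p\partial_q(\Phi\xi_{pq})=0$. Therefore
\[
\big\langle\partial_pu,\Phi\dot X_p\big\rangle=-\langle\partial_tu,b\rangle-\int\partial_q\Phi\,\xi_{jq}\,\partial_ju,
\qquad b:=\partial_j\Phi\,\xi_{0j}.
\]
Using \eqref{eq:weak} once more, now with $\psi=b$, we arrive at
\begin{equation}\label{eq:Edot}
\dot E=-\int bF+\int c_j\,\partial_ju,
\end{equation}
where
\[
c_j:=a_{ij}\partial_ib-\partial_q\Phi\,\xi_{jq}+a_{ij}\,\partial_i\Phi\,\dot w-\dot\Phi\,\widetilde\Omega_j .
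\]
Both $b$ and $c_j$ are supported in $Q_2$, and $b$ is smooth. From \eqref{eq:moll} and \eqref{eq:Phi} we obtain
\begin{equation}\label{eq:bc}
s^{-1}|b|+|\nabla b|+s|\partial_tb|+|c_j|\le Cs\,G_sN_s .
\end{equation}

\vskip2mm

\noindent{\bf Step 4. }(The estimate at one scale.)
Put
\[
W:=MG\cdot M(G+\Gamma),\qquad W_s(z):=\inf_{Q_s(z)}W .
\]
The function $W_s(z)$ is upper semicontinuous in $(z,s)$. By Lemma~\ref{lem:HL} and the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:W}
\int_{Q_r(z)}W\le C\varepsilon r^n\quad\text{for all } z,r .
\end{equation}
If $y,y'\in Q_s(z)$ and $\sigma\ge s$, then $Q_\sigma(y)\subset Q_{3\sigma}(y')$. Hence
$G_sN_s\le CW_s(z)$ on $Q_s(z)$. In both integrals of \eqref{eq:Edot} we insert the identity
\[
1=\int_{Q_3}\eta_s(y-z)\dd z,\qquad y\in Q_2 .
\]
The functions $b\,\eta_s(\cdot-z)$ and $c_j\,\eta_s(\cdot-z)$ have compact support in $Q_s(z)$, and \eqref{eq:lip} and
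\eqref{eq:bc} give
\[
\Lip\big(b\,\eta_s(\cdot-z)\big)+\|c_j\,\eta_s(\cdot-z)\|_{L^\infty}\le Cs^{-n-1}W_s(z).
\]
By the definition of $f$, it follows that
\begin{equation}\label{eq:onescale}
|\dot E(s)|\le C\int_{Q_3}W_s(z)f(z,s)\dd z .
\end{equation}

\vskip2mm

\noindent{\bf Step 5. }(Summation over the scales.)
We argue as in the Carleson embedding theorem. For $\tau>0$ let
\[
\mathcal T_\tau:=\{(z,s)\in Q_3\times(0,1]\mid W_s(z)>\tau\}.
\]
The balls $Q_s(z)$ with $(z,s)\in\mathcal T_\tau$ are contained in $Q_4\cap\{W>\tau\}$. By the Vitali lemma there are
disjoint balls $Q_{s_k}(z_k)$ among them such that each $(z,s)\in\mathcal T_\tau$ satisfies $s\le2s_k$ and
$z\in Q_{3s_k}(z_k)$ for some $k$. By \eqref{eq:super},
\[
\begin{split}
\iint_{\mathcal T_\tau}f(z,s)\,\frac{{\rm d}z\,{\rm d}s}{s}
&\le\sum_k\int_0^{2s_k}s^{-n-2}\int_{Q_{3s_k}(z_k)}\mu(Q_s(z))\dd z\dd s\\
&\le C\sum_ks_k\,\mu(Q_{7s_k}(z_k)).
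\end{split}
\]
For each $y\in Q_{s_k}(z_k)$ we have $Q_{7s_k}(z_k)\subset Q_{8s_k}(y)$, and hence
$\mu(Q_{7s_k}(z_k))\le Cs_k^{n+1}u^*(y)$. Therefore
\[
\iint_{\mathcal T_\tau}f(z,s)\,\frac{{\rm d}z\,{\rm d}s}{s}
\le C\sum_k\int_{Q_{s_k}(z_k)}u^*\dd z\le C\int_{Q_4\cap\{W>\tau\}}u^*\dd z .
\]
We integrate in $\tau$, and then use \eqref{eq:onescale}, \eqref{eq:W} and \eqref{eq:frostman}:
\[
\int_0^1|\dot E(s)|\,\frac{{\rm d}s}{s}\le C\int_{Q_4}Wu^*\dd z\le C\varepsilon I .
\]
This is \eqref{eq:goal}.
\end{pf}

\begin{prop}\label{prop:decay}
There exists $C=C(n,m,\lambda)$ such that
\[
f(0,\theta)\le C\big(\theta^\gamma+\theta^{-n-1}\varepsilon\big)I,\qquad0<\theta\le1/8 .
\]
\end{prop}

\begin{pf}
We note that a ball of radius at most one which meets $Q_1$ is contained in $Q_3$.
If $b\in C_0^\infty(Q_\theta)$ and $\Lip(b)\le1$, then $\|b\|_{C^\beta}\le C$, and $b$ satisfies
\eqref{eq:Gamma} with $\Gamma=2\cdot1_{Q_3}$. After division by a constant, Proposition~\ref{prop:key} applies and gives
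\begin{equation}\label{eq:bF}
\int bF\le C\varepsilon I .
\end{equation}

We turn to $\nabla u$. Fix $\zeta\in C_0^\infty(Q_1)$ with $\zeta=1$ on $Q_{1/2}$. Let $h$ be the energy solution of
\[
\partial_th-\partial_i(a_{ij}\partial_jh)
=(\partial_t\zeta)u-a_{ij}\,\partial_i\zeta\,\partial_ju-\partial_i\big(a_{ij}(\partial_j\zeta)u\big)
\quad\text{in }\R^{n+1}
\]
which vanishes for $t\le-1$. Then $v:=\zeta u-h$ belongs to $L^2_tH^1_x$ on bounded time intervals, vanishes for $t\le-1$,
and satisfies
\[
\partial_tv-\partial_i(a_{ij}\partial_jv)=\zeta F .
\]
Let $g_1,\dots,g_n$ be row vector valued functions with $|g|\le1_{Q_1}$, and let $\phi$ be the corresponding solution of
\eqref{eq:adjoint}. It vanishes for $t\ge1$. By Lemma~\ref{lem:adjoint} with $\beta=\gamma/2$,
\[
\|\phi\|_{C^\beta}+\|1_{Q_3}\nabla\phi\|_{\cM}\le C .
\]
We mollify the equations for $v$ and $\phi$ and use $\int\partial_t(\phi^sv^s)=0$. This gives
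\[
\int\phi^s(\zeta F)^s-\int\partial_i\phi^s\,(a_{ij}\partial_jv)^s
+\int(a_{ij}\partial_i\phi-g_j)^s\,\partial_jv^s=0 .
\]
Letting $s\to0$, we obtain
\[
\int g_j\partial_jv=\int\zeta\phi F .
\]
By Lemma~\ref{lem:poincare} and the boundedness of $\phi$, the function $\varphi=\zeta\phi$ satisfies \eqref{eq:Gamma} with
$\Gamma=C(1+|\nabla\phi|)1_{Q_3}$. We apply Proposition~\ref{prop:key} and take the supremum over $g$, to find
\[
\int_{Q_1}|\nabla v|\le C\varepsilon I .
\]
In $Q_{1/2}$ we have $u=v+h$, and $h$ solves the homogeneous equation. By \eqref{eq:decay0} and \eqref{eq:top},
\[
\int_{Q_\theta}|\nabla u|\le C\varepsilon I+C\theta^{n+1+\gamma}\int_{Q_{1/2}}\big(|\nabla u|+|\nabla v|\big)
\le C\big(\varepsilon+\theta^{n+1+\gamma}\big)I .
\]
Together with \eqref{eq:bF}, this proves the proposition.
\end{pf}

\noindent
{\bf Proof of Theorem~\ref{Thm:1}. }
Let $u$ be a weak solution in $Q_1$. By linearity we may assume that $\|\nabla u\|_{L^2(Q_1)}\le1$.

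\vskip2mm

\noindent{\bf Step 1. }
Let $\delta(z)=1-d(z,0)$ and $0<\kappa<1$. For $z\in Q_1$ we put
\[
\omega(z,r):=\delta(z)^{\frac n2}\max\Big\{\frac r{\delta(z)},\kappa\Big\}^{-\alpha},\qquad
V(z):=\sup_{0<r\le\delta(z)}\omega(z,r)f(z,r),
\]
and we set $V=0$ outside $Q_1$. If $V(z)>\tau$, then by \eqref{eq:fL2} there is a ball $Q_r(z)\subset Q_1$ such that
\[
r^n\le C\kappa^{-2\alpha}\tau^{-2}\int_{Q_r(z)}|\nabla u|^2 .
\]
The Vitali lemma shows that $[V]\le C\kappa^{-\alpha}<\infty$.

\vskip2mm

\noindent{\bf Step 2. }
We show that for $0<\theta\le1/8$
\begin{equation}\label{eq:V}
V\le K_\theta+\nu M_{\cH}V,\qquad\nu:=C\theta^{-\alpha}\big(\theta^\gamma+\theta^{-n-1}\varepsilon\big),
\end{equation}
where $K_\theta$ is independent of $\kappa$, and $C$ is independent of $\theta$ and $\kappa$.
Let $z\in Q_1$ and $0<\rho\le\delta(z)$. If $\rho>\theta\delta(z)/16$, then \eqref{eq:fL2} gives
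$\omega(z,\rho)f(z,\rho)\le K_\theta$. Otherwise $r:=\rho/\theta\le\delta(z)/16$, so that $Q_{12r}(z)\subset Q_1$.
The rescaled form of Proposition~\ref{prop:decay} is
\[
f(z,\rho)\le C\big(\theta^\gamma+\theta^{-n-1}\varepsilon\big)\,r^{-n}
\int_{Q_{4r}(z)}\sup_{0<\sigma\le8r}f(y,\sigma)\dd\cH(y).
\]
For $y\in Q_{4r}(z)$ and $\sigma\le8r$ we have $\frac34\delta(z)\le\delta(y)\le\frac54\delta(z)$ and $\sigma\le\delta(y)$, and
\[
\omega(z,\rho)\le\theta^{-\alpha}\omega(z,r)\le C\theta^{-\alpha}\omega(y,\sigma).
\]
Thus $\omega(z,\rho)f(y,\sigma)\le C\theta^{-\alpha}V(y)$, and \eqref{eq:V} follows.

\vskip2mm

\noindent{\bf Step 3. }
Since $\alpha<\gamma$, we can choose first $\theta$ and then $\varepsilon_0$ so that $\nu\le1/(2C_*)$ for
$\varepsilon\le\varepsilon_0$. Let $V_1=\max\{V-2K_\theta,0\}$. The definition of the integral with respect to $\cH$ gives
$M_{\cH}V\le2K_\theta+M_{\cH}V_1$. Hence \eqref{eq:V} implies
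\[
V_1\le\nu M_{\cH}V_1 .
\]
By Lemma~\ref{lem:cap} we have $[V_1]\le\frac12[V_1]$, and $[V_1]$ is finite by Step 1. Therefore $[V_1]=0$.
Then $M_{\cH}V_1=0$, and so $V\le2K_\theta$ at every point. Letting $\kappa\to0$, we conclude that
\begin{equation}\label{eq:fdecay}
f(z,r)\le Cr^\alpha,\qquad z\in Q_{7/8},\quad0<r\le1/8 .
\end{equation}

\vskip2mm

\noindent{\bf Step 4. }
By \eqref{eq:weak}, $|\langle\partial_tu,\psi\rangle|\le C\Lip(\psi)\mu(Q)$ for $\psi\in C_0^\infty(Q)$.
By \eqref{eq:chi}, $\dot u^s=-\chi_q*\partial_qu$. Hence \eqref{eq:lip} and \eqref{eq:fdecay} give
\[
|\dot u^s|+s|\nabla u^s|+s^2|\partial_tu^s|\le Cf(\cdot,s)\le Cs^\alpha
\quad\text{in } Q_{7/8},\quad 0<s\le1/8 .
\]
Thus $u^s$ converges uniformly in $Q_{7/8}$ to a representative of $u$, and $|u-u^s|\le Cs^\alpha$.
The choice $s=d(z,z')/16$ proves \eqref{eq:holder} for all $z,z'\in Q_{7/8}$. Continuity in the whole of $Q_1$ follows by rescaling.

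Finally let $z\in Q_{1/2}$ and $r\le1/8$; for larger $r$, \eqref{eq:morrey} is trivial. Let $\zeta\in C_0^\infty(Q_{2r}(z))$ satisfy
$0\le\zeta\le1$, $\zeta=1$ on $Q_r(z)$ and $|\nabla\zeta|^2+|\partial_t\zeta|\le Cr^{-2}$. We test the mollified equation with
$\zeta^2(u^s-u(z))^{\rm T}$ and let $s\to0$, which is allowed because $u^s\to u$ uniformly. By the Young inequality,
\[
\int_{Q_r(z)}|\nabla u|^2\le C\int_{Q_{2r}(z)}\big(r^{-2}+|\Omega|^2\big)|u-u(z)|^2\le Cr^{n+2\alpha}.
\]
This proves \eqref{eq:morrey}.
\hfill$\Box$

\vskip3mm

\noindent
{\bf Proof of Corollary~\ref{cor:1}. }
Let $a=\sqrt{\det g}\,g^{-1}$, and let $\Pi(x)$ be the orthogonal projection onto the normal space of $\mathcal N$ at $u(x)$.
The harmonic map equation is $-\partial_i(a_{ij}\partial_ju)=a_{ij}(\partial_i\Pi)\partial_ju$. Since $\Pi^2=\Pi=\Pi^{\rm T}$ and
$\Pi\partial_ju=0$, the map $u$ is a time independent solution of \eqref{eq:main} with
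\[
\Omega_j=a_{ij}\big(\Pi\,\partial_i\Pi-(\partial_i\Pi)\Pi\big)\in so(m),\qquad|\Omega|\le C|\nabla u| .
\]
Outside a set of zero $(n-2)$-dimensional Hausdorff measure, we have $R^{2-n}\int_{B_{3R}(x)}|\nabla u|^2\to0$ as $R\to0$
(see \cite[Chapter IV]{Gi}). At such a point, \eqref{eq:quasi} shows that $\|\Omega1_{Q_R((x,0))}\|_{\cM}\to0$.
By Theorem~\ref{Thm:1}, $u$ is H\"older continuous in a neighborhood of $x$.
\hfill$\Box$

\section{Proof of Theorem~\ref{Thm:2}}\label{sec:4}

In this section $n=2$, $a$ is the identity matrix, and
\[
\Omega_j=A_j(u)[\nabla u],\qquad F=\Omega_j\partial_ju .
\]
Constants may depend on $A_1,A_2$ and $D$. We first deduce a gradient bound from Theorem~\ref{Thm:1}.

\begin{prop}\label{prop:grad}
Let $A_1,A_2$ be bounded Borel functions. There exists $\varepsilon_2\in(0,1]$ with the following property. If $u$ is a weak solution of
the differential equation in \eqref{eq:flow} in $Q_r(z_0)$, $z_0=(x_0,t_0)$, and
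\[
\|\nabla u(t)\|_{L^2(B_r(x_0))}\le\varepsilon\le\varepsilon_2\quad\text{for a.e. } t\in(t_0-r^2,t_0+r^2),
\]
then $u$ is H\"older continuous in $Q_{r/2}(z_0)$, and $|\nabla u|\le C\varepsilon/r$ a.e.\ in $Q_{r/4}(z_0)$.
\end{prop}

\begin{pf}
By scaling, let $Q_r(z_0)=Q_1$. We have $\|\Omega\|_{\cM}\le C\varepsilon$. If $\varepsilon_2$ is small, Theorem~\ref{Thm:1} applies with
$\gamma=1$ and $\alpha=3/4$. Since $|F|\le C|\nabla u|^2$, \eqref{eq:morrey} gives
\[
\int_{Q_\rho(z)}|F|\le C\varepsilon^2\rho^{\frac72},\qquad z\in Q_{1/2},\quad 0<\rho\le1/2 .
\]
The heat kernel $\mathcal K$ of $\R^2$ satisfies $|\nabla\mathcal K(z)|\le Cd(z,0)^{-3}$. Summing over dyadic values of $\rho$, we see that
$P:=\mathcal K*(F1_{Q_{1/2}})$ satisfies $|\nabla P|\le C\varepsilon^2$ in $Q_{1/2}$. The function $\nabla(u-P)$ solves the heat equation in
$Q_{1/2}$, and its $L^2$ norm there is at most $C\varepsilon$. Hence it is bounded by $C\varepsilon$ in $Q_{1/4}$.
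\end{pf}

\noindent
{\bf Proof of Theorem~\ref{Thm:2}. }
If $u\in C([0,T];H^1)$, then $\{\nabla u(t)\mid0\le t\le T\}$ is compact in $L^2(D)$. Thus the hypothesis of
Proposition~\ref{prop:grad} holds on all sufficiently small balls in $D\times(0,T)$, and (1) follows.

To prove (2), let $u,\widetilde u$ be finite energy solutions with the same data which satisfy \eqref{eq:jump}.
Let $[0,t_0]$ be the largest interval on which they agree, and suppose that $t_0<T$. Taking $t_0$ as the initial time, we may
assume $t_0=0$. It suffices to show that $v:=u-\widetilde u$ vanishes for small positive times.

\vskip2mm

\noindent{\bf Step 1. }
The weak continuity in $H^1$ and \eqref{eq:jump} imply that
\[
\limsup_{t\downarrow0}\|\nabla u(t)-\nabla u_0\|_{L^2}\le\varepsilon_1 ,
\]
and the same holds for $\widetilde u$. Put $U:=|\nabla u|+|\nabla\widetilde u|$. There exists $R>0$ with $2R^2\le T$ such that
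\[
\|U(t)\|_{L^2(D\cap B_R(x))}\le6\varepsilon_1,\qquad x\in D,\quad0\le t\le2R^2 .
\]
Let $6\varepsilon_1\le\varepsilon_2$. At each $(x,t)\in D\times(0,R^2)$ we apply Proposition~\ref{prop:grad} with the radius
$r=\min\{\sqrt t,\dist(x,\partial D)\}$. This radius is a $1$-Lipschitz function of $(x,t)$ for the metric $d$, and we obtain
\[
U(x,t)\le C\varepsilon_1\big(t^{-\frac12}+\dist(x,\partial D)^{-1}\big)\quad\text{a.e.\ in } D\times(0,R^2).
\]
The Hardy inequality in the Lipschitz domain $D$ then gives, for a.e.\ $t\in(0,R^2)$,
\begin{equation}\label{eq:hardy}
\|U(t)\psi\|_{L^2}\le C\varepsilon_1\big(\|\nabla\psi\|_{L^2}+t^{-\frac12}\|\psi\|_{L^2}\big),\qquad\psi\in H^1_0(D).
\end{equation}
The constant $C$ is independent of $R$ and of the solutions.

\vskip2mm

\noindent{\bf Step 2. }
Since $A_1,A_2$ are bounded and Lipschitz continuous, we have
\[
|\partial_tv-\Delta v|\le C\big(U|\nabla v|+U^2|v|\big).
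\]
We know that $v\in L^\infty(0,T;H^1_0)$. By \eqref{eq:hardy}, $\partial_tv\in L^2(\tau,R^2;H^{-1})$ for each $\tau>0$.
We may therefore take $v$ as a test function, which gives
\[
\begin{split}
\frac12\frac{\rm d}{{\rm d}t}\|v\|_{L^2}^2+\|\nabla v\|_{L^2}^2
&\le C\big(\|Uv\|_{L^2}\|\nabla v\|_{L^2}+\|Uv\|_{L^2}^2\big)\\
&\le C\varepsilon_1\big(\|\nabla v\|_{L^2}^2+t^{-1}\|v\|_{L^2}^2\big).
\end{split}
\]
We fix $\varepsilon_1$ so small that $C\varepsilon_1\le1/8$. Then $t^{-1/4}\|v(t)\|_{L^2}^2$ is non-increasing on $(0,R^2)$.

\vskip2mm

\noindent{\bf Step 3. }
It remains to show that this quantity tends to zero as $t\downarrow0$. Let $C'$ denote constants which may depend on the norms of
$u$ and $\widetilde u$ in $L^\infty(0,T;H^1)$. Since $v(0)=0$ and $\partial_tv-\Delta v\in L^\infty(0,T;L^1)$, we have
\[
\Big|\int_Dv(t)\cdot\psi\dd x\Big|\le C't\big(\|\nabla\psi\|_{L^2}+\|\psi\|_{L^\infty}\big)
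\]
for $\psi\in C_0^\infty(D)$, and by approximation for $\psi\in H^1_0\cap L^\infty$. We choose
$\psi=v(t)/\langle v(t)\rangle$, where $\langle v\rangle=(1+|v|^2)^{1/2}$. By the Cauchy--Schwarz inequality and the embedding
$H^1(D)\hookrightarrow L^3(D)$,
\[
\|v(t)\|_{L^2}^2\le\Big(\int_D\frac{|v(t)|^2}{\langle v(t)\rangle}\dd x\Big)^{\frac12}
\Big(\int_D|v(t)|^2\langle v(t)\rangle\dd x\Big)^{\frac12}\le C't^{\frac12}.
\]
Hence $t^{-1/4}\|v(t)\|_{L^2}^2\to0$, and Step 2 shows that $v=0$ on $[0,R^2]$. This contradicts the choice of $t_0$.
Finally, every solution in $C([0,T];H^1)$ satisfies \eqref{eq:jump}, which proves the last assertion.
\hfill$\Box$

\begin{thebibliography}{99}

\bibitem{Ba} C. Bayer, \emph{Regularity and Rivi\`ere's $GL(m)$-gauge construction for elliptic systems with antisymmetric potentials in arbitrary dimensions}, arXiv:2609.00826.

\bibitem{BDS} V. B\"ogelein, F. Duzaar and C. Scheven, \emph{Weak solutions to the heat flow for surfaces of prescribed mean curvature}, Trans. Amer. Math. Soc. \textbf{365} (2013), 4633--4677.

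\bibitem{CLL} Y. Chen, J. Li and F.-H. Lin, \emph{Partial regularity for weak heat flows into spheres}, Comm. Pure Appl. Math. \textbf{48} (1995), 429--448.

\bibitem{COS} Y.-W. Chen, K. H. Ooi and D. Spector, \emph{Capacitary maximal inequalities and applications}, J. Funct. Anal. \textbf{286} (2024).

\bibitem{CLZ} D. R. Cheng, L. Lin and X. Zhou, \emph{Energy convexity and uniformity of the $H$-surface flow in $\R^3$ with Dirichlet boundary condition}, arXiv:2609.30740.

\bibitem{CF} F. Chiarenza and M. Frasca, \emph{Morrey spaces and Hardy--Littlewood maximal function}, Rend. Mat. Appl. \textbf{7} (1987), 273--279.

\bibitem{CLMS} R. Coifman, P.-L. Lions, Y. Meyer and S. Semmes, \emph{Compensated compactness and Hardy spaces}, J. Math. Pures Appl. \textbf{72} (1993), 247--286.

\bibitem{Fe} M. Feldman, \emph{Partial regularity for harmonic maps of evolution into spheres}, Comm. Partial Differential Equations \textbf{19} (1994), 761--790.

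\bibitem{Freh} J. Frehse, \emph{A discontinuous solution of a mildly nonlinear elliptic system}, Math. Z. \textbf{134} (1973), 229--230.

\bibitem{Frei} A. Freire, \emph{Uniqueness for the harmonic map flow from surfaces to general targets}, Comment. Math. Helv. \textbf{70} (1995), 310--338.

\bibitem{Gi} M. Giaquinta, \emph{Multiple Integrals in the Calculus of Variations and Nonlinear Elliptic Systems}, Princeton University Press, 1983.

\bibitem{HW} T. Huang and C. Wang, \emph{On uniqueness of heat flow of harmonic maps}, arXiv:1208.1470.

\bibitem{IW} W. Ishizuka and C. Wang, \emph{Harmonic maps from manifolds of $L^\infty$-Riemannian metrics}, Calc. Var. Partial Differential Equations \textbf{32} (2008), 387--405.

\bibitem{Li} G. M. Lieberman, \emph{Second Order Parabolic Differential Equations}, World Scientific, 1996.

\bibitem{MS} D. Martino and A. Schikorra, \emph{Non-regularizing properties of $n$-Laplace systems with antisymmetric potentials in critical Lebesgue spaces}, arXiv:2608.23105.

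\bibitem{Mo} J. Moser, \emph{A Harnack inequality for parabolic differential equations}, Comm. Pure Appl. Math. \textbf{17} (1964), 101--134.

\bibitem{Na} J. Nash, \emph{Continuity of solutions of parabolic and elliptic equations}, Amer. J. Math. \textbf{80} (1958), 931--954.

\bibitem{Re} O. Rey, \emph{Heat flow for the equation of surfaces with prescribed mean curvature}, Math. Ann. \textbf{291} (1991), 123--146.

\bibitem{Ri} T. Rivi\`ere, \emph{Conservation laws for conformally invariant variational problems}, Invent. Math. \textbf{168} (2007), 1--22.

\bibitem{RS} T. Rivi\`ere and M. Struwe, \emph{Partial regularity for harmonic maps and related problems}, Comm. Pure Appl. Math. \textbf{61} (2008), 451--463.

\bibitem{Ru} M. Rupflin, \emph{An improved uniqueness result for the harmonic map flow in two dimensions}, Calc. Var. Partial Differential Equations \textbf{33} (2008), 329--341.

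\bibitem{Sc} D. Schlagenhauf, \emph{A discontinuous solution of the critical $n$-Laplace system with antisymmetric potential}, arXiv:2608.24393.

\bibitem{ST} J. Sterbenz and D. Tataru, \emph{Energy dispersed large data wave maps in $2+1$ dimensions}, Comm. Math. Phys. \textbf{298} (2010), 139--230.

\bibitem{Ta} T. Tao, \emph{Global regularity of wave maps I. Small critical Sobolev norm in high dimension}, Internat. Math. Res. Notices (2001), 299--328.

\bibitem{Wa} C. Wang, \emph{Partial regularity for flows of $H$-surfaces, II}, Electron. J. Differential Equations (1999), No. 08, 1--8.

\bibitem{LW} L. Wang, \emph{Harmonic map heat flow with rough boundary data}, Trans. Amer. Math. Soc. \textbf{364} (2012), 5265--5283.

\end{thebibliography}

\end{document}
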